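\documentclass{elsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\sn}{\operatorname{sn}}
\begin{document}

\begin{frontmatter}
\title{A Liouville theorem for sphere packings in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sphere packing which triangulates Euclidean three-space is shown to be
determined by its combinatorics up to M\"obius transformations. No bound on the
degrees or the radii and no Delaunay condition is assumed. The rigidity is local:
the position of the neighbors of a ball is already determined by the tangencies
within fifty radii of its center. Rigidity also holds in the three-sphere and,
for bounded radii, in hyperbolic space. It is then shown that a closed manifold
with an almost flat, non-overlapping sphere packing metric of bounded geometry
admits a conformally flat structure.
\end{abstract}

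\begin{keyword}
sphere packing, rigidity, Liouville theorem, conformally flat manifold, discrete
Riemannian geometry
\end{keyword}
\end{frontmatter}

\section{Introduction}

Thurston \cite{thurston} showed that a finite circle packing whose nerve
triangulates the sphere is determined by that nerve up to M\"obius
transformations. Rodin and Sullivan \cite{rodinsullivan} proved that the infinite
hexagonal packing is rigid, which was the key to their proof that circle packings
approximate the Riemann map. Schramm \cite{schramm} then established rigidity for
all packings which triangulate the plane or the disk (see also Z. He \cite{he}).
The three-dimensional theory begins with Cooper and Rivin \cite{cooperrivin}, who
introduced a scalar curvature for sphere packings and used it to prove that a
finite packing whose nerve triangulates $S^3$ cannot be deformed. Glickenstein
\cite{glickenstein} defined a combinatorial Yamabe flow from this curvature and
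found the Laplacian which governs it. Much is now known about finite complexes.
We mention the global rigidity theorem of Xu \cite{xu}, the related work of He,
Hu and Lei \cite{hehulei}, and the study of the flow by Ge, Jiang and Shen
\cite{gejiangshen}. The flow on infinite triangulations has recently been
considered by Ji \cite{ji}. As far as we know, however, the theorems of
Rodin--Sullivan and Schramm have had no counterpart for sphere packings.

The obstacle is the one met in \cite{glickenstein}. The coefficients of the
Laplacian can be negative, so the maximum principle is lost, and the convexity
which replaces it in \cite{cooperrivin,xu} is used on a finite complex. There is
one case in which a standard argument applies. If the two packings being compared
are both Delaunay, then the contact points on each ball span convex ideal
polyhedra, and Cauchy's rigidity argument can be applied one ball at a time.
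Pinkall and Springborn \cite{pinkallspringborn} proved a Liouville theorem in this
spirit for vertex scalings of Delaunay triangulations. But even periodic sphere
packings need not be Delaunay, and nothing is known in advance about the second
packing.

We shall prove rigidity without such an assumption. If a packing triangulates
$\mathbb R^3$, then every packing with the same tangencies, wherever it
accumulates, is its image under a M\"obius transformation. The same is true in
$S^3$, and in $\mathbb H^3$ when the radii are bounded (Theorem~\ref{global}). In
contrast with the plane, the reason is local. The star of a ball of radius $r$ is
determined exactly by the tangencies within distance $50r$ of its center
(Theorem~\ref{local}). This is an analogue of Liouville's theorem that conformal
maps in space are M\"obius transformations. It also limits the geometry which the
metrics of \cite{cooperrivin,glickenstein} can represent. If a closed manifold
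has a non-overlapping sphere packing metric of bounded geometry whose dihedral
angle defects are small enough, then it admits a conformally flat structure
(Theorem~\ref{gap}). This excludes, for instance, all Nil and Sol manifolds.

The proof looks at a ball which is nearly smallest among those at which two
packings differ. Near such a ball the first packing is so tight that the second
has no room to buckle, and Cauchy's count of sign changes goes through although
neither packing is convex. The sign count is Cauchy's, and the device of averaging
two isometric figures in Lemma~\ref{polygon} is in the tradition of Cohn-Vossen
and Pogorelov \cite{pogorelov}.

\section{Geometric structures and M\"obius packings}

Let $\mathcal S$ be a connected simplicial complex which is a three-manifold
without boundary. It may be infinite. The link of a vertex is a finite
triangulated two-sphere. The link of an edge $\{i,j\}$ is a cycle, which we call
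its \emph{ring}. Balls are closed round balls in $S^3$, and two balls
\emph{overlap} if their interiors meet. M\"obius transformations may reverse
orientation.

\begin{defn}
A \emph{realization} of the star of a vertex $i$ is a family of balls $B_k$, one
for each vertex of the star, such that no two overlap and $B_k$ is tangent to
$B_\ell$ whenever $\{k,\ell\}$ is an edge of the star. A \emph{M\"obius packing}
on a set $U$ of vertices consists of a realization of the star of each $i\in U$,
such that for adjacent $i,j\in U$ the two realizations agree on the star of
$\{i,j\}$ up to a M\"obius transformation.
\end{defn}

Further tangencies are allowed. Any packing in $S^3$ in which adjacent vertices of
$\mathcal S$ correspond to tangent balls is a M\"obius packing.

Let $X$ be $S^3$, $\mathbb R^3$ or $\mathbb H^3$, with curvature $\kappa=1,0,-1$,
and let $\sn r$ be $\sin r$, $r$ or $\sinh r$ accordingly. We embed $X$
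conformally in $S^3$ in the usual way.

\begin{defn}
A family $P=\{B_i\}$ of balls in $X$, with centers $x_i$ and radii $r_i$,
\emph{triangulates} an open set $\Omega\subset X$ if it realizes every star of
$\mathcal S$ and the geodesic simplices spanned by the centers form a locally
finite triangulation of $\Omega$ isomorphic to $\mathcal S$. On the sphere we
require $r_i+r_j<\pi$ for every edge.
\end{defn}

\begin{rem}
\label{examples}
The 600-cell gives an example in $S^3$, and the vertices and cell centers of the
honeycomb $\{3,5,3\}$ give one in $\mathbb H^3$. In $\mathbb R^3$ one can fill the
octahedral holes of any close packing of unit balls \cite{fernique}. If one starts
from the hexagonal close packing and fills the tetrahedral holes too, the new
balls have $1/r=2+\sqrt6>3$. By the formula for the signed heights in
\cite[Section 4]{glickenstein}, the edge dual to a triangle between two such balls
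has negative length, so this packing is not Delaunay. For packings obtained by
repeating this operation see \cite{chen}.
\end{rem}

For two balls in $X$ with radii $r,r'$ and centers at distance $D$, put
\[
\Lambda=\frac{\sn^2(D/2)-\sn^2((r-r')/2)}{\sn r\,\sn r'}.
\]
Then $2\Lambda-1$ is their inversive distance, so $\Lambda$ is M\"obius invariant.
It is at least $1$ if the balls do not overlap and equals $1$ if they are tangent.
Suppose that $B_k$ and $B_\ell$ are tangent to $B_i$ and that their centers
subtend the angle $\vartheta_{k\ell}$ at $x_i$. The law of cosines gives
\begin{equation}
\Lambda(B_k,B_\ell)=\frac{\sin^2(\vartheta_{k\ell}/2)}{\tau_k\tau_\ell},
\qquad\text{where}\quad \tau_k=\frac{\sn r_k}{\sn(r_i+r_k)}. \label{lambda}
\end{equation}

We also recall the metrics of \cite{cooperrivin,glickenstein}. A \emph{sphere
packing metric} is a positive function $r$ on the vertices for which the lengths
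$r_i+r_j$ make every tetrahedron Euclidean. This means that
\[
Q_{ijk\ell}=\Big(\frac1{r_i}+\frac1{r_j}+\frac1{r_k}+\frac1{r_\ell}\Big)^2
-2\Big(\frac1{r_i^2}+\frac1{r_j^2}+\frac1{r_k^2}+\frac1{r_\ell^2}\Big)>0.
\]
Let $\delta_{ij}$ be $2\pi$ minus the sum of the dihedral angles at $\{i,j\}$. The
link of $i$ is a spherical cone surface, and by the Gauss--Bonnet theorem the
scalar curvature $K_i$, which is $4\pi$ minus the total solid angle, equals
$\sum_j\delta_{ij}$. We call $r$ \emph{flat} if all $\delta_{ij}$ vanish. We call
it \emph{non-overlapping} if, in the link of each vertex $i$, any two vertices
$k,\ell$ are at distance at least $2\arcsin\sqrt{\tau_k\tau_\ell}$. If $r$ is flat
and non-overlapping, then every star embeds isometrically in $\mathbb R^3$, and by
(\ref{lambda}) these embeddings form a M\"obius packing.

\section{Angles of a packing}

If a plane segment $[a,b]$ does not contain $z$, let $\angle([a,b];z)\in(-\pi,\pi)$
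be the signed angle which it subtends at $z$. A segment with endpoint $z$ is given
the angle $0$. We extend $\angle$ additively to chains of segments. It vanishes on
a cycle contained in a convex set which misses $z$. If $z$ is a vertex of a simple
polygon $\Pi$, then $\angle(\Pi;z)$ is the interior angle at $z$, taken with the
sign of the orientation of $\Pi$.

Fix a realization of the star of $i$, and orient the link $L$ of $i$. Given a
vertex $j$ of $L$, apply an orientation-preserving M\"obius transformation which
takes $B_i$ and $B_j$ to the half-spaces $\mathbb C\times(-\infty,0]$ and
$\mathbb C\times[1,\infty)$. We call the result the \emph{view from $j$}. It is
unique up to a rigid motion of $\mathbb C$. Every other ball $B_k$ now rests on
$\mathbb C$ at a point $c_k$ and has a diameter $d_k\le1$. We have
\begin{equation}
\Lambda(B_j,B_k)=\frac1{d_k},\qquad
\Lambda(B_k,B_\ell)=\frac{|c_k-c_\ell|^2}{d_kd_\ell}. \label{view}
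\end{equation}
Simplices of $L$ not containing $j$ will be drawn in $\mathbb C$ as the convex
hulls of the points $c_k$.

\begin{lem}
\label{uncovered}
Let $\sigma$ be an edge or triangle of $L$ not containing $j$. If
$|w-c_k|^2\ge d_k$ for all $k\in\sigma$, then $w$ does not lie in the image of
$\sigma$.
\end{lem}

\begin{pf}
Suppose that $w=\sum\mu_kc_k$ is a convex combination, and let
$d=\sum\mu_kd_k\in(0,1]$. The balls of $\sigma$ are mutually tangent, so
\[
d\le\sum_k\mu_k|w-c_k|^2=\sum_{k<\ell}\mu_k\mu_\ell|c_k-c_\ell|^2
=\sum_{k<\ell}\mu_k\mu_\ell d_kd_\ell\le\frac{d^2}2,
\]
which is impossible. \qed
\end{pf}

The balls in the ring of $\{i,j\}$ have $d_k=1$. Hence the ring is drawn as a
polygon $\Pi_j$ with unit sides whose vertices are at mutual distance at least
$1$. Such a polygon is simple. Indeed, if two nonadjacent sides met, then each
would have an endpoint within $1/2$ of the common point, and this forces the sides
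to coincide. We traverse $\Pi_j$ as the boundary of the star of $j$ in $L$. Let
$\epsilon_j=\pm1$ be its orientation, and let $\phi_{ijk}\in(0,2\pi)$ be its
interior angle at $c_k$. This angle is M\"obius invariant. It may exceed $\pi$.

\begin{lem}
\label{symmetric}
The sign $\epsilon_j$ does not depend on $j$, and $\phi_{ijk}=\phi_{ikj}$.
\end{lem}

\begin{pf}
Let $\{j,k\}$ be an edge of $L$. Let $\Pi_j^\circ$ be the ring of $\{i,j\}$ without
its two edges at $k$, and let $\Pi_k^\circ$ be the ring of $\{i,k\}$ without its
two edges at $j$. The sum of the triangles of $L$ containing neither $j$ nor $k$
has boundary $-\Pi_j^\circ-\Pi_k^\circ$. In the view from $j$, none of these
triangles or their edges contains $c_k$, by (\ref{view}) and
Lemma~\ref{uncovered}. Thus
\[
\epsilon_j\phi_{ijk}=\angle(\Pi_j^\circ;c_k)=-\angle(\Pi_k^\circ;c_k).
\]
The view from $k$ is obtained by a map $z\mapsto a/(z-c_k)+b$, and the contact
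point of $B_j$ goes to $b$. The angle which two points subtend at $c_k$ is minus
the angle which their images subtend at $b$. So the right side is
$\epsilon_k\phi_{ikj}$. Both angles are positive and $L$ is connected, and the
lemma follows. \qed
\end{pf}

Exchanging $i$ and $j$ replaces $\Pi_j$ by a congruent polygon. Consequently, in a
M\"obius packing the angle $\phi_{ijk}$ depends only on the triangle $\{i,j,k\}$,
and not on the star in which it is measured.

Now take two realizations of the star of $i$, and mark the data of the second with
primes. By Lemma~\ref{symmetric}, after reversing the orientation of $L$ and
reflecting the second realization if necessary, all the polygons $\Pi_j$ and
$\Pi_j'$ run counterclockwise. Call an edge $\{j,k\}$ of $L$ \emph{defective} if
$\phi_{ijk}'\ne\phi_{ijk}$, and give it the sign of the difference. Let $W$ be the
set of endpoints of defective edges. A \emph{panel} is a maximal set of triangles
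of $L$ which is connected across edges that are not defective.

\begin{lem}
\label{panels}
For each panel $F$ there is an orientation-preserving M\"obius transformation
$g_F$ with $g_FB_i=B_i'$ and $g_FB_k=B_k'$ for every vertex $k$ of $F$. In
particular, if $W$ is empty then the two realizations are M\"obius equivalent.
\end{lem}

\begin{pf}
For a triangle $\{j,k,\ell\}$ of $L$, exactly one orientation-preserving M\"obius
transformation takes $B_i,B_j,B_k,B_\ell$ to $B_i',B_j',B_k',B_\ell'$. In the
views from $j$ it is the rigid motion taking $c_k,c_\ell$ to $c_k',c_\ell'$. If
$\phi_{ijk}'=\phi_{ijk}$, then the two triangles at $\{j,k\}$ give the same
motion. \qed
\end{pf}

Suppose finally that the first realization belongs to a family which triangulates
an open subset of $X$. The contact points on $B_i$ are given by directions at
$x_i$, and the view from $j$ is a stereographic projection of these directions
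from the direction of $x_j$. After a translation,
$|c_k|=a\cot(\vartheta_{jk}/2)$ for some $a>0$, and $\arg c_k$ is the azimuth of
$x_k$ around the edge $\{i,j\}$. Therefore
\[
|c_k-c_\ell|=\frac{a\sin(\vartheta_{k\ell}/2)}
{\sin(\vartheta_{jk}/2)\sin(\vartheta_{j\ell}/2)}.
\]
Comparing (\ref{lambda}) with (\ref{view}) gives $a=\tau_j$ and
\begin{equation}
|c_k|^2=\frac{\tau_j}{\tau_k}\,d_k-\tau_j^2. \label{radius}
\end{equation}
The sides of $\Pi_j$ subtend at $0$ the dihedral angles around $\{i,j\}$. These
lie in $(0,\pi)$ and add up to $2\pi$, so $\Pi_j$ is strictly star-shaped about
$0$.

\section{Changes of sign}

We need a form of Cauchy's lemma in which only one of the two polygons is convex.

\begin{lem}
\label{polygon}
Consider two closed plane polygons with the same side lengths $s_1,\dots,s_m>0$.
Let their sides have directions $\psi_n$ and $\psi_n'$, chosen in $\mathbb R$ so
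that $\psi_{n+m}=\psi_n+2\pi$ and $\psi_{n+m}'=\psi_n'+2\pi$. Put
$\theta_n=\psi_n-\psi_{n-1}$ and $\theta_n'=\psi_n'-\psi_{n-1}'$. If
\[
\theta_n>0,\qquad\theta_n+\theta_n'>0,\qquad\theta_n'\ne\theta_n
\]
for all $n$, then the cyclic sequence $\theta_n'-\theta_n$ changes sign at least
four times.
\end{lem}

\begin{pf}
The numbers $\mu_n=(\psi_n+\psi_n')/2$ are strictly increasing. Let $D$ be the
$2\pi$-periodic function with $D(\mu_n)=\psi_n'-\psi_n$ which is linear between
these points. Its slopes $2(\theta_n'-\theta_n)/(\theta_n'+\theta_n)$ are nonzero
and less than $2$.

If there are fewer than four changes of sign, then a period of $D$ consists of one
increasing and one decreasing arc. By the intermediate value theorem there is a
$\beta$ with $D(\beta)=D(\beta+\pi)$. Call this value $\alpha$. Replacing $\beta$
by $\beta+\pi$ if necessary, we have $D>\alpha$ on $(\beta,\beta+\pi)$ and
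$D<\alpha$ on $(\beta-\pi,\beta)$. The bound on the slopes gives $|D-\alpha|<2\pi$
on both intervals. Hence
\[
\cos\Big(\psi_n+\frac\alpha2-\beta\Big)-\cos\Big(\psi_n'-\frac\alpha2-\beta\Big)
=2\sin(\mu_n-\beta)\sin\frac{D(\mu_n)-\alpha}2\ge0,
\]
with equality only if $D(\mu_n)=\alpha$. Multiply by $s_n$ and sum. The left side
gives zero because both polygons close up. So $D$ is constant, a contradiction.
\qed
\end{pf}

In the rest of this section we keep the two realizations of the star of $i$. The
first comes from a family which triangulates an open subset of $X$, and the
numbers $\tau_k$ refer to it. The second is arbitrary.

\begin{lem}
\label{four}
Let $j\in W$, and suppose that
\begin{equation}
\frac1{\tau_k}<\tau_j+\frac1{\tau_j}\qquad\text{for all }k\in W. \label{tight}
\end{equation}
Then the signs of the defective edges change at least four times around $j$.
\end{lem}

\begin{pf}
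We work in the two views from $j$. Since $0<d_k\le1$, (\ref{radius}) and
(\ref{tight}) give
\begin{equation}
|c_k|^2<d_k\qquad\text{for all }k\in W\setminus\{j\}. \label{close}
\end{equation}
Let $\{j,p_1\},\dots,\{j,p_m\}$ be the defective edges at $j$ in cyclic order.
Write $a_n=c_{p_n}$ and $\phi_n=\phi_{ijp_n}$, and let $A_n$ be the arc of $\Pi_j$
from $a_n$ to $a_{n+1}$. The polygons $\Pi_j$ and $\Pi_j'$ are simple and have the
same number of sides, so
\begin{equation}
\sum_n(\phi_n'-\phi_n)=0. \label{sum}
\end{equation}
In particular $m\ge2$. The triangles at $j$ along $A_n$ belong to a single panel
$F$, and the rigid motion $g_F$ takes $A_n$ to $A_n'$. The polygons
$a_1\cdots a_m$ and $a_1'\cdots a_m'$ therefore have the same side lengths
$s_n=|a_{n+1}-a_n|\ge1$. We shall apply Lemma~\ref{polygon} to them.

Let $\omega_n\in(0,2\pi)$ be the angle which $A_n$ subtends at $0$, so that
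$\sum\omega_n=2\pi$. Put
\[
\eta_n^+=\angle([a_{n+1},0];a_n),\qquad\eta_n^-=\angle([0,a_{n-1}];a_n),\qquad
\gamma_n=\eta_n^-+\eta_n^+.
\]
The numbers $\eta_n^+$ and $\eta_{n+1}^-$ are the signed base angles of the
triangle $0a_na_{n+1}$, and their sum is $\pi-\omega_n$. By (\ref{close}) we have
$|a_n|<1$ for all $n$, so $[a_n,a_{n+1}]$ is strictly the longest side of this
triangle. Both base angles are therefore less than $\pi/2$ and less than
$\omega_n$ in absolute value. Thus
\begin{equation}
\gamma_n<\pi,\qquad\gamma_n<\omega_{n-1}+\omega_n. \label{gamma}
\end{equation}
Define $\gamma_n'=\gamma_n+\phi_n'-\phi_n$, $\theta_n=\pi-\gamma_n$ and
$\theta_n'=\pi-\gamma_n'$. Modulo $2\pi$, the numbers $\theta_n$ and $\theta_n'$
are the angles through which the two polygons turn at $a_n$ and $a_n'$. Each of
the two sequences has sum $2\pi$. It remains to prove that
$\gamma_n+\gamma_n'<2\pi$.

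Fix $n$. The segments $[0,a_h]$ cut $\Pi_j$ into simple polygons, one for each
arc. Adding the interior angles at $a_n$ of two of them gives
\[
\phi_n=\angle(A_{n-1};a_n)+\angle(A_n;a_n)+\gamma_n.
\]
On the other hand $\phi_n'=\sum_h\angle(A_h';a_n')$, and the terms $h=n-1,n$ are
the same as in the first realization. Hence
$\gamma_n'=\sum_{h\ne n-1,n}\angle(A_h';a_n')$. We claim that the arcs can be
replaced by their chords:
\begin{equation}
\gamma_n'=\sum_{h\ne n-1,n}\angle([a_h',a_{h+1}'];a_n'). \label{chords}
\end{equation}

We prove this one panel at a time. Let $F$ be a panel, let $H$ be the set of
$h\ne n-1,n$ for which the triangles along $A_h$ belong to $F$, and assume that
$H$ is not empty. Put $w=g_F^{-1}(a_n')$. We must show that
\begin{equation}
\sum_{h\in H}\angle(A_h;w)=\sum_{h\in H}\angle([a_h,a_{h+1}];w). \label{onepanel}
\end{equation}
The ball $B_{p_n}'$ has diameter $1$ and overlaps no other ball, so
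\begin{equation}
|w-c_k|^2\ge d_k\qquad\text{for every vertex }k\ne j,p_n\text{ of }F. \label{far}
\end{equation}
By (\ref{close}), those of these vertices which belong to $W$ lie in
\[
V=\{z:|z|<|z-w|\}.
\]
This applies to $a_h$ and $a_{h+1}$ for $h\in H$. So $V$ is an open half-plane
which contains $0$ and the chords, and misses $w$.

If $p_n$ is a vertex of $F$, then $w=a_n$. For $h\in H$ this point lies outside
the sector at $0$ containing $A_h$. So $A_h$ subtends at $w$ the same angle as the
path $[a_h,0]+[0,a_{h+1}]$. This path lies in $V$ and can be replaced by the
chord, which gives (\ref{onepanel}).

If $p_n$ is not a vertex of $F$, then $H$ indexes all the arcs belonging to $F$.
Let $F^\circ$ be the sum of the triangles of $F$ which do not contain $j$. The
boundary of $F$ consists of defective edges, so
\[
\partial F^\circ=E-\sum_{h\in H}A_h,
\]
where $E$ is a chain of defective edges of $F$ not containing $j$. By (\ref{far})
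and Lemma~\ref{uncovered}, no triangle of $F^\circ$ and no edge of these arcs
contains $w$. Hence $\sum_{h\in H}\angle(A_h;w)=\angle(E;w)$. The chain $E$ has
the same boundary as the sum of the chords, and both lie in $V$. This gives
(\ref{onepanel}) again, and (\ref{chords}) follows.

Finally, a triangle with two sides $a,b$ enclosing an angle $t$ has third side $s$
given by
\[
s^2=(a-b)^2+4ab\sin^2(t/2).
\]
If $a,b\ge1$, then $s\ge2\sin(t/2)$. If $0<a,b<1$, then strict convexity in each
of $a$ and $b$ gives $s^2<\max\{1,4\sin^2(t/2)\}$, so $s\ge1$ implies
$s<2\sin(t/2)$. Apply the first fact to $a_n'a_h'a_{h+1}'$ and the second to
$0a_ha_{h+1}$. These triangles have the same base $s_h$, so
\[
|\angle([a_h',a_{h+1}'];a_n')|<\min\{\omega_h,2\pi-\omega_h\}\le\omega_h.
\]
By (\ref{chords}) we get $\gamma_n'\le2\pi-\omega_{n-1}-\omega_n$, and
(\ref{gamma}) gives $\gamma_n+\gamma_n'<2\pi$. \qed
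\end{pf}

\begin{prop}
\label{smaller}
If $W$ is not empty, then there are $j,k\in W$ such that
\[
\tau_j^2\le\frac23\qquad\text{and}\qquad\frac1{\tau_k}\ge\tau_j+\frac1{\tau_j}.
\]
\end{prop}

\begin{pf}
At most three vertices of $L$ have $\tau_j^2>2/3$. Otherwise (\ref{lambda}) would
give four unit vectors with all inner products less than $-1/3$, and their sum
would have negative square length. So if the proposition fails, then
(\ref{tight}) holds for all but at most three $j\in W$.

Take a connected component of the plane graph formed by the defective edges, with
$v$ vertices, $e$ edges and $f$ faces. The identity (\ref{sum}) does not depend on
(\ref{tight}), and it shows that the signs change at least twice around every
vertex. By Lemma~\ref{four} there are at least $4v-6$ changes in all. Now count
them by faces. A face of length $n\ge3$ has at most $2\lfloor n/2\rfloor\le2n-4$
corners at which the sign changes. The total is therefore at most
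$4e-4f=4v-8$, a contradiction. \qed
\end{pf}

\section{Rigidity}

Suppose that $P$ triangulates an open subset of $X$ and that a M\"obius packing is
given on a set $U$ of vertices. Call $i\in U$ \emph{defective} if some triangle at
$i$ has different angles in the two. If $i$ is not defective, its two stars are
M\"obius equivalent by Lemma~\ref{panels}. If it is, then every vertex of the
corresponding set $W$ which lies in $U$ is defective too, because the angle of a
triangle does not depend on the star in which it is measured.

\begin{thm}
\label{local}
Let $P$ triangulate an open set $\Omega\subset\mathbb R^3$. Suppose that the
closed ball of radius $50r_i$ about $x_i$ lies in $\Omega$, and let $U$ be the set
of vertices whose centers lie in this ball. Then in every M\"obius packing on $U$,
the star of $i$ is a M\"obius image of the star of $i$ in $P$.
\end{thm}

\begin{pf}
Suppose that $i$ is defective, and take $j,k$ from Proposition~\ref{smaller}. Then
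\[
1+\frac{r_i}{r_k}=\frac1{\tau_k}\ge\sqrt{\frac23}+\sqrt{\frac32}=\frac5{\sqrt6}.
\]
So $r_k\le qr_i$, where $q=\sqrt6/(5-\sqrt6)<1$. Repeat the argument at $k$, and
so on. The centers obtained stay within distance
\[
r_i(1+2q+2q^2+\cdots)=5(5+2\sqrt6)\,r_i<50r_i
\]
of $x_i$, so each new vertex is in $U$ and is defective. We obtain infinitely many
distinct vertices in a compact subset of $\Omega$. This contradicts local
finiteness. \qed
\end{pf}

\begin{thm}
\label{global}
Let $P=\{B_i\}$ triangulate $X$, where $X$ is $S^3$, $\mathbb R^3$ or
$\mathbb H^3$. In the last case assume that the radii are bounded above. Let
$\{B_i'\}$ be any family of balls in $S^3$ which realizes every star of
$\mathcal S$. Then there is a unique M\"obius transformation $g$ with $gB_i=B_i'$
for all $i$.
\end{thm}

\begin{pf}
We first show that no vertex is defective. In $\mathbb R^3$ this follows from
Theorem~\ref{local}. In the other two cases put $b=\cot r$ or $b=\coth r$. Then
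\[
\frac1{\tau_k}=\frac{b_i+b_k}{\sqrt{b_i^2+\kappa}}.
\]
If $i$ is defective, Proposition~\ref{smaller} gives defective neighbors $j,k$
with
\begin{equation}
(b_i+b_j)^2\ge\frac32(b_i^2+\kappa),\qquad
b_k-b_i\ge\frac{b_j^2+\kappa}{b_i+b_j}>0. \label{step}
\end{equation}
On the sphere the complex is finite, and (\ref{step}) fails at a defective vertex
where $b$ is largest.

In $\mathbb H^3$, let all radii be at most $R$. We have $b_j\ge b_i/6$. This is
clear if $b_i\le6$, since $b_j>1$. If $b_i>6$, then (\ref{step}) gives
$(b_i+b_j)^2\ge\frac{35}{24}b_i^2>(\frac76b_i)^2$. Also
$b_j^2-1\ge b_j^2/\cosh^2R$. Hence
\[
b_k\ge\Big(1+\frac1{42\cosh^2R}\Big)b_i.
\]
Iterating, we find a path of distinct vertices whose radii have finite sum. Their
centers lie in a compact set, which is again impossible.

So for each $i$ there is a M\"obius transformation $g_i$ taking the star of $i$ in
$P$ to the corresponding balls $B_k'$. If $i$ and $j$ are adjacent, then
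$g_j^{-1}g_i$ preserves $B_i$, $B_j$ and each ball of their ring. In the view from
$j$ it is an isometry of the plane which fixes the vertices of a simple polygon,
so it is the identity. Since $\mathcal S$ is connected, all the $g_i$ agree. The
same argument gives uniqueness. \qed
\end{pf}

\begin{cor}
\label{similar}
Let $P$ and $P'$ be packings, each with pairwise disjoint interiors, which
triangulate $\mathbb R^3$ or $\mathbb H^3$ with the same complex $\mathcal S$. If
$P$ is hyperbolic, assume that its radii are bounded. Then $P$ and $P'$ lie in the
same space, and they differ by a similarity of $\mathbb R^3$ or an isometry of
$\mathbb H^3$. In particular every automorphism of $\mathcal S$ is induced by such
a map.
\end{cor}

\begin{pf}
A compact subset of $X$ meets only finitely many balls of either packing. This
follows from local finiteness for the balls of radius at most $1$, and from a
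volume count for the others. Thus a Euclidean packing accumulates exactly at
$\infty$, and a hyperbolic one accumulates only on the sphere at infinity. When
the radii are bounded it accumulates on the whole of that sphere. A hyperbolic
packing always has more than one accumulation point. Indeed, if there were only
one, almost all vertices would lie in an arbitrarily small half-space, and the
tetrahedra could not cover $\mathbb H^3$. The map $g$ of Theorem~\ref{global}
takes one accumulation set to the other, and the corollary follows. \qed
\end{pf}

\begin{cor}
Let $P$ be as in Theorem~\ref{global} and invariant under a group $\Gamma$ of
isometries of $X$. If a family of balls realizes every star of $\mathcal S$ and is
equivariant under a representation $\rho$ of $\Gamma$ in the M\"obius group, then
$\rho$ is conjugate to the inclusion of $\Gamma$.
\end{cor}

\begin{pf}
The maps $\rho(\gamma)g$ and $g\gamma$ agree on every ball of $P$, so they are
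equal. \qed
\end{pf}

For example, if a packing triangulates a closed hyperbolic manifold, then it
survives no deformation of the conformally flat structure which changes the
conjugacy class of the holonomy.

\section{Almost flat metrics}

If edge lengths are unrestricted, then every closed three-manifold has piecewise
flat metrics of bounded geometry with arbitrarily small dihedral angle defects.
One takes the geodesic edge lengths of a fine, fat triangulation of a Riemannian
metric \cite{cms}. We now show that sphere packing metrics behave differently.

\begin{thm}
\label{gap}
For every $C\ge1$ there is an $\varepsilon>0$ with the following property. Suppose
that a closed triangulated three-manifold $M$ has a non-overlapping sphere packing
metric with
\[
1\le r_i\le C,\qquad Q_{ijk\ell}\ge1/C,\qquad|\delta_{ij}|\le\varepsilon
\]
for all vertices, tetrahedra and edges. Then $M$ admits a conformally flat
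structure.
\end{thm}

\begin{pf}
The tetrahedra allowed by the first two bounds form a compact family, so their
solid angles are at least some $c=c(C)>0$. A vertex lying in $d$ tetrahedra has at
most $d$ neighbors. Hence $K_i=\sum_j\delta_{ij}$ gives
$cd\le4\pi+\varepsilon d$, and the degrees are bounded once $\varepsilon\le c/2$.

Call a connected triangulated three-manifold, finite or not, a \emph{model} if it
carries a flat non-overlapping metric satisfying the first two bounds. A model is
complete, so its universal cover is a family of balls which triangulates
$\mathbb R^3$. By comparing volumes, there is an $N=N(C)$ such that in this cover
any two vertices at distance at most $50C$ are joined by a path of fewer than $N$
edges.

Let $\mathcal N(v)$ be the union of the stars of the vertices within $N$ edges of
$v$. Given $\eta>0$, we can choose $\varepsilon$ so that every $\mathcal N(v)$ in
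$M$ is isomorphic to the corresponding subcomplex of a model whose radii $r^v$
differ there from $r$ by less than $\eta$. For otherwise take pointed
counterexamples with $\varepsilon\to0$. The degrees are bounded, so a subsequence
converges, in the sense that larger and larger neighborhoods of the base vertex
become isomorphic and their radii converge. The limit is a model, which is a
contradiction.

Let $f_v$ be a piecewise affine embedding of the star of $v$ in $\mathbb R^3$
which is isometric for $r^v$ and has $f_v(v)=0$. Let $\Sigma_v$ be the resulting
realization. Suppose that $w$ is adjacent to $v$. Pull $r^w$ back to the universal
cover of the model for $v$. By the choice of $N$, this gives a M\"obius packing on
the vertices within distance $50C$ of a lift of $v$. By Theorem~\ref{local}, the
stars of $v$ for $r^v$ and for $r^w$ are M\"obius equivalent. Hence there is a
M\"obius transformation $g_{vw}$ which takes the balls of the star of $\{v,w\}$ in
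$\Sigma_w$ to those in $\Sigma_v$.

The orientation of the polygon of an edge is the direction in which its ring runs
around it. So $g_{vw}$ preserves orientation exactly when $f_vf_w^{-1}$ does. As in
Lemma~\ref{panels}, a M\"obius transformation is determined by its effect on the
orientation and on four mutually tangent balls, and it depends continuously on
these balls. It follows that $g_{uv}g_{vw}=g_{uw}$ for every triangle
$\{u,v,w\}$, and that $g_{vw}$ is uniformly close to a Euclidean isometry when
$\eta$ is small. We put $g_{vv}=1$.

It remains to construct charts. Give $\mathbb R^3\times\mathbb R^2$ the form
$|y|^2-2ab$, so that M\"obius transformations act linearly. A point $x$
corresponds to the null line through $(x,1,|x|^2/2)$, and $\infty$ to the line
through $\xi=(0,0,1)$. The ball with center $x$ and radius $\rho$ corresponds to
the unit vector $\rho^{-1}(x,1,(|x|^2-\rho^2)/2)$. Let $e_i^v$ be the vectors of
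the balls in $\Sigma_v$. For a point $p$ in the star of $v$ with barycentric
coordinates $t_i$, define
\[
Y_v(p)=\sum t_ir_ie_i^v,\qquad\Xi_v(p)=\sum t_ig_{vi}\xi.
\]
On the star of $\{v,w\}$ we have $Y_v=g_{vw}Y_w$ and $\Xi_v=g_{vw}\Xi_w$. If $r_i$
is replaced by $r_i^v$ and $g_{vi}\xi$ by $\xi$, then these two vectors span a
Lorentzian plane whose null lines are $\infty$ and $f_v(p)$. For small $\eta$, the
plane spanned by $Y_v(p)$ and $\Xi_v(p)$ therefore has one null line near $\infty$
and one near $f_v(p)$. Call the latter $F_v(p)$.

The map $F_v$ is continuous, and it is $C^1$-close to $f_v$ on each tetrahedron.
So for small $\eta$, the map $F_vf_v^{-1}$ differs from the identity by a locally
$\frac12$-Lipschitz map. Thus $F_v$ is a local homeomorphism on the open star of
$v$. Since $F_v=g_{vw}F_w$ where two open stars meet, these maps define a
conformally flat structure on $M$. \qed
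\end{pf}

Goldman \cite{goldman} proved that closed Nil and Sol manifolds have no
conformally flat structure. We conclude the following.

\begin{cor}
On a closed Nil or Sol manifold, every non-overlapping sphere packing metric with
$1\le r_i\le C$ and $Q_{ijk\ell}\ge1/C$ has an edge with
$|\delta_{ij}|>\varepsilon(C)$, however fine the triangulation is.
\end{cor}

\section{Further Remarks}

The second family in Theorem~\ref{global} cannot be allowed to overlap freely. In
Remark~\ref{examples}, replace one ball in a tetrahedral hole by the other ball of
$S^3$ tangent to its four neighbors. All the tangencies are kept, but the result is
not a M\"obius image of the original. On the other hand, we have only used
non-overlapping within each star, and the second family is not assumed to
triangulate anything.

Two questions about the hypotheses remain. In hyperbolic space the upper bound on
the radii is used only to obtain a definite gain in (\ref{step}), and we do not
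know whether it can be removed. We also do not know whether a single star can have
two inequivalent realizations. If it cannot, then the collar of fifty radii in
Theorem~\ref{local} is unnecessary.

Our theorems concern metrics whose dihedral angles add up to $2\pi$ around every
edge. The stationary points of the combinatorial Yamabe flow satisfy only the
weaker condition $K_i=0$, a distinction stressed at the end of
\cite{glickenstein}. On a finite complex this condition determines the metric up
to scale \cite{xu}. On an infinite complex the corresponding statement would be a
Liouville theorem for positive harmonic functions rather than for conformal maps,
and our argument does not prove it.

\end{document}
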